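\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,mathtools,mathrsfs,amsthm}
\usepackage{hyperref}

\newcommand*{\FF}{\mathbb{F}}
\newcommand*{\NN}{\mathbb{N}}
\newcommand*{\ZZ}{\mathbb{Z}}
\newcommand*{\RR}{\mathbb{R}}
\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\EE}{\mathbb{E}}
\newcommand*{\A}{\mathtt{A}}
\newcommand*{\W}{\mathtt{W}}
\newcommand*{\ta}{\mathtt{a}}
\newcommand*{\1}{\mathbf{1}}
\newcommand*{\mb}[1]{\mathbf{#1}}
\newcommand*{\st}{\,:\,}
\newcommand*{\ball}[2]{\mathrm{B}(#1,#2)}
\newcommand*{\inn}{\mathrm{in}}
\newcommand*{\out}{\mathrm{out}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Bin}{Bin}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

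\title{Unique Gibbs Measures and Nonergodic Glauber Dynamics on Trees and Other Cayley Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that uniqueness of the Gibbs measure does not imply ergodicity of Glauber dynamics, even for shift-invariant nearest-neighbor interactions with a finite alphabet and no hard constraints. On every nonamenable Cayley graph there is such an interaction whose only Gibbs measure is a local recoding of an i.i.d.\ process, but whose dynamics can remember an arbitrary bit at every site for all time. This property characterizes nonamenability. Nonergodic examples exist on every group which is not supramenable, including all solvable groups of exponential growth. With interactions on unit balls they can also satisfy a logarithmic Sobolev inequality uniformly over all volumes and boundary conditions. Among linear and elementary amenable groups, the Stroock--Zegarli\'nski ergodicity theorem therefore holds only for the virtually nilpotent ones.
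\end{abstract}

\section{Introduction, Main Results}

The ferromagnetic Ising model can remember its initial state for exactly one reason. At low temperature it has several Gibbs measures, and Glauber dynamics started in one of them stays there. When the Gibbs measure is unique, every initial state converges to it.

It is natural to expect the same of any spin system. Glauber dynamics is reversible, it has no driving force, and it can change any spin at a positive rate. For shift-invariant initial states the expectation is confirmed by the theorem of Holley \cite{holley} on $\ZZ^d$, and by its extension to free groups and other groups with periodic approximations due to Shriver \cite{shriver}. Free energy density decreases, and the state approaches the set of Gibbs measures. The question left by these results is what happens to all the other initial states.

In the present paper we show that a homogeneous system can have unlimited memory without any phase transition. This happens on every nonamenable group and on many amenable ones. The equilibrium theory of our examples is trivial, since a local change of variables makes the sites independent.

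The memory is sustained by free energy which arrives from infinity. Each site of a certain infinite forest receives energetic packets from its children, and fuses three of them into one packet for its parent. The interaction does not know where the forest is. Its geometry is written in the packets, together with the data being stored, and every fusion corrects errors in both.

\subsection{Related work}

For attractive systems, ergodicity is equivalent to uniqueness of the Gibbs measure; see \cite[Chapter IV]{liggett}. Holley and Stroock \cite{hs} showed that on $\ZZ$ and $\ZZ^2$ every stationary measure is Gibbs, without assuming attractiveness. On $\ZZ^d$, Stroock and Zegarli\'nski \cite{sz} showed that Dobrushin--Shlosman mixing is equivalent to a uniform logarithmic Sobolev inequality and implies ergodicity. More recently, Marcovici and Taati \cite{mt} proved exponential ergodicity for finite-range, positive-rate systems on $\ZZ^d$ which preserve an i.i.d.\ measure.

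On trees, fast relaxation in finite volume can coexist with several Gibbs measures \cite{bkmp,msw}. The work closest to ours is that of Lammers and Toninelli \cite{lt}, who constructed a stationary non-Gibbs measure for the Ising model on the $3$-regular tree. It too is driven from infinity, but it lives at low temperature, where there are many Gibbs measures. We know of no earlier example, on any group, of a shift-invariant finite-range interaction without hard constraints which has a unique Gibbs measure and nonergodic Glauber dynamics.

Several ingredients are borrowed. Supplying every site from infinity is the Ponzi scheme familiar from the theory of amenability \cite{bw}. Labels are divided among children as in Shamir's secret sharing \cite{shamir}. Our `controls' are auxiliary variables in the spirit of \cite{es}, and failures are bounded by counting explanations, as in Toom's work \cite{toom}.

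\subsection{Precise statements of basic definitions and main theorems}

Let $\Gamma$ be an infinite group with a finite symmetric generating set $S$ not containing the identity $e$. We use the Cayley graph with edges $\{\gamma,s\gamma\}$. Write $\ball{\gamma}{R}$ for its closed balls and $b_R=\abs{\ball{e}{R}}$. For a finite alphabet $\A$, the shift action on $\A^\Gamma$ is $(\gamma\mb{x})(v)=\mb{x}(v\gamma)$. A function on $\A^\Gamma$ is \emph{local} if it depends on finitely many sites.

An \emph{interaction} is a function $\varphi\colon\A^\Gamma\to\RR$ depending only on the sites in $\ball{e}{1}$. The formal Hamiltonian is $\sum_\gamma\varphi(\gamma\mb{x})$. We call $\varphi$ \emph{nearest-neighbor} if
\[ \varphi(\mb{x})=\sum_{s\in S}J_s\big(\mb{x}(e),\mb{x}(s)\big) \]
for some functions $J_s\colon\A^2\to\RR$. Unlike in \cite{shriver}, the pair interaction may depend on the direction $s$.

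Let $\mb{x}^{v\to\ta}$ be $\mb{x}$ with the letter at $v$ replaced by $\ta$. In the \emph{Glauber dynamics} $(\mb{X}_t)_{t\ge0}$, each site $v$ is resampled at rate $1$ from the probability vector
\[ c_v(\mb{x},\ta)\ \propto\ \exp\Big\{-\sum_{\gamma\in\ball{v}{1}}\varphi(\gamma\,\mb{x}^{v\to\ta})\Big\}. \]
The dynamics is \emph{ergodic} if the law of $\mb{X}_t$ converges weakly to the same limit from every initial state.

For finite $\Lambda\subset\Gamma$, let $\mu_\Lambda^{\mb{y}}$ be the finite-volume Gibbs measure with boundary condition $\mb{y}$. A measure is \emph{Gibbs} if these are its conditional laws, or equivalently if it is preserved by each kernel $c_v$ \cite{georgii}. A measure $\nu$ satisfies a \emph{logarithmic Sobolev inequality} on $\Lambda\subseteq\Gamma$ with constant $C$ if, for all local $f$,
\[ \Ent_\nu(f^2)\le C\sum_{v\in\Lambda}\sum_{\ta\in\A}\int\big(f(\mb{x}^{v\to\ta})-f(\mb{x})\big)^2\,\nu(d\mb{x}). \]

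A nonempty set $T\subseteq\Gamma$ is \emph{paradoxical} if there are two injections $T\to T$ which have disjoint images and move points a bounded distance. By Tarski's theorem, $\Gamma$ itself is paradoxical if and only if it is nonamenable. A group with no paradoxical subset is called \emph{supramenable}; see \cite{rosenblatt,kmr}. A free subsemigroup on two generators is paradoxical, so many amenable groups are not supramenable.

Let $\W$ be a nonempty finite set. We say that the dynamics \emph{stores $\W$ on $T$ with error $\varepsilon$} if there is a local function $D\colon\A^\Gamma\to\W\cup\{\varnothing\}$ with the following property: for every \emph{message} $\mb{w}\in\W^T$ there is an initial configuration such that
\[ \PP\big(D(v\mb{X}_t)=\mb{w}(v)\big)\ge1-\varepsilon\qquad\text{for all }v\in T\text{ and all }t\ge0. \]

\begin{mainthm}\label{thm:A}
Let $T\subseteq\Gamma$ be paradoxical, let $\W$ be finite, and let $0<\varepsilon<1$. There is a nearest-neighbor interaction $\varphi$ on a finite alphabet such that:
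\begin{enumerate}
\item[(i)] There is exactly one Gibbs measure. It is the image of an i.i.d.\ measure under a shift-equivariant homeomorphism, and it satisfies a logarithmic Sobolev inequality on $\Gamma$.
\item[(ii)] The Glauber dynamics stores $\W$ on $T$ with error $\varepsilon$.
\end{enumerate}
Uniqueness of the Gibbs measure and (ii) also hold for every interaction sufficiently close to $\varphi$.
\end{mainthm}

Even the strongest form of Dobrushin--Shlosman mixing does not prevent this.

\begin{mainthm}\label{thm:B}
Under the same hypotheses there is an interaction, not necessarily nearest-neighbor, which satisfies (i), (ii) and the following:
\begin{enumerate}
\item[(iii)] Every $\mu_\Lambda^{\mb{y}}$ satisfies a logarithmic Sobolev inequality on $\Lambda$, with a constant independent of $\Lambda$ and $\mb{y}$.
\item[(iv)] For $\Lambda'\subseteq\Lambda$, the marginal of $\mu_\Lambda^{\mb{y}}$ on $\Lambda'$ depends only on the values of $\mb{y}$ within distance $2$ of $\Lambda'$.
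\end{enumerate}
\end{mainthm}

\begin{cor}\label{cor:many}
If $\Gamma$ is not supramenable, then the interactions of Theorems \ref{thm:A} and \ref{thm:B}, with $\W=\{0,1\}$ and $\varepsilon=1/4$, have one Gibbs measure and uncountably many extremal stationary measures. In particular their dynamics is not ergodic.
\end{cor}

Combining these results with classical arguments in the other direction gives two characterizations.

\begin{mainthm}\label{thm:C}
\begin{enumerate}
\item[(a)] $\Gamma$ is nonamenable if and only if some interaction with a unique Gibbs measure stores $\{0,1\}$ on all of $\Gamma$ with error $1/4$.
\item[(b)] Consider the statement that uniqueness of the Gibbs measure together with (iii) implies ergodicity. It is true if $\Gamma$ has subexponential growth and false if $\Gamma$ is not supramenable. If $\Gamma$ is linear or elementary amenable, it is true if and only if $\Gamma$ is virtually nilpotent.
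\end{enumerate}
\end{mainthm}

Part (b) does not cover supramenable groups of exponential growth. We also do not decide whether uniqueness alone implies ergodicity for shift-invariant finite-range interactions on $\ZZ^d$, $d\ge3$. Our alphabets are very large, and we make no attempt to reduce them.

\section{Definitions}\label{sec:defs}

Fix $T$, $\W$, $\varepsilon$ and an element $s_0\in S$. Put $S_0=\{s_0\}$ for Theorem \ref{thm:A} and $S_0=S$ for Theorem \ref{thm:B}, and let $\kappa=\abs{S_0}$. Otherwise the two constructions are identical. They depend on an integer $m$, a time scale $\tau$ and an inverse temperature $\beta$, which are chosen in that order in Section \ref{sec:proof}.

\subsection{A forest and its labels}

By composing the two injections we obtain $3m+1$ injections $T\to T$ which have pairwise disjoint images and move points a bounded distance. For each of these maps $f$ and each $v\in T$, draw an arrow from $f(v)$ to $v$. Every site has at most one outgoing arrow, so at most one of the arrows into $v$ lies on a cycle. For each $v$, keep $3m$ incoming arrows which lie on no cycle.

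The result is a forest on $T$ in which every site has $3m$ \emph{children} and at most one \emph{parent}. Number the children of each site from $1$ to $3m$. Call the number of $y$ its \emph{index} $j(y)$, and put $j(y)=0$ if $y$ has no parent. For $1\le a\le m$, the children with indices $3a-2,3a-1,3a$ form \emph{team} $a$.

A \emph{route} is a word $(t_1,\dots,t_\ell)\in S^\ell$ with $2\le\ell\le R$. Choose $R$ large enough that every $y$ with a parent has a route for which $t_\ell\cdots t_1y$ is that parent, and fix one such route for each $y$. Sites without a parent get an arbitrary route.

Choose a prime $q>3m$ large enough that there is a surjection
\[ \FF_q\to\{\text{routes}\}\times\{0,1,\dots,3m\}\times\W, \]
and fix one. A \emph{label} is a pair $\lambda=(\alpha,\theta)\in\FF_q^2$. Through the surjection, $\alpha$ determines a route of length $\ell(\lambda)$, an index $j(\lambda)$ and a \emph{symbol} in $\W$. We write $\theta(\lambda)$ for the second coordinate. We also associate to $\lambda$ the affine function
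\[ L_\lambda(j)=\alpha+\theta j. \]
Its values at any two points of $\FF_q$ determine $\lambda$.

Given a message $\mb{w}$, assign a label $\lambda_v$ to each $v\in T$. Choose its first coordinate to encode the route of $v$, the index of $v$ and the symbol $\mb{w}(v)$. Choose the second coordinates so that
\begin{equation}\label{eq:share}
\theta(\lambda_y)=L_{\lambda_v}\big(j(y)\big)\qquad\text{whenever $y$ is a child of $v$.}
\end{equation}
Since $j(y)\ne0$ in $\FF_q$, this equation determines each of $\theta(\lambda_y),\theta(\lambda_v)$ from the other. So we may choose one value in each tree of the forest and propagate it.

The interaction defined below uses the finite set of all labels. It does not depend on the message or on the assignment $v\mapsto\lambda_v$.

\subsection{Packets and reactions}

A \emph{species} is a pair $\sigma=(\lambda,k)$ with $1\le k\le\ell(\lambda)$. Its direction $t(\sigma)\in S$ is the $k$th letter of the route of $\lambda$. It is \emph{terminal} if $k=\ell(\lambda)$.

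A \emph{register} is a pair $(v,\sigma)$ with $v\in\Gamma$. We picture it on the edge from $v$ to $t(\sigma)v$, and say that it is \emph{located} at $v$. It has a content $\xi(v,\sigma)\in\ZZ_3=\{0,1,2\}$, and it \emph{holds a packet} if the content is $1$. Fix an injection $\iota$ from the species into $\NN$, and give the three contents the energies
\[ E_\sigma(0)=0,\qquad E_\sigma(1)=R+\ell(\lambda)-k,\qquad E_\sigma(2)=9R\cdot2^{\iota(\sigma)}. \]
Thus a terminal packet has energy $R$, and every packet has energy less than $2R$.

Let $G$ be the $\ZZ_3$-vector space with two basis vectors $\out(\sigma)$, $\inn(\sigma)$ for each species. To \emph{apply} $z\in G$ at $v$ is to add, for each $\sigma$, the coefficient of $\out(\sigma)$ to $\xi(v,\sigma)$ and the coefficient of $\inn(\sigma)$ to $\xi(t(\sigma)^{-1}v,\sigma)$. The following elements of $G$ are called \emph{reactions}:
\begin{itemize}
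\item \emph{Transports}: $\out(\lambda,k+1)-\inn(\lambda,k)$, for $1\le k<\ell(\lambda)$.
\item \emph{Fusions}: $\out(\lambda,1)-\sum_{i=1}^3\inn(\lambda_i,\ell(\lambda_i))$, where the indices of $\lambda_1,\lambda_2,\lambda_3$ are $3a-2,3a-1,3a$ for some $1\le a\le m$, and $\theta(\lambda_i)=L_\lambda(j(\lambda_i))$ for $i=1,2,3$.
\item \emph{Decays}: $-\out(\sigma)$, for every species $\sigma$.
\end{itemize}
A reaction changes at most four registers, each by $\pm1$. These registers have distinct species, because routes have length at least $2$.

Define a probability vector $p$ on the reactions by giving each fusion mass $\varepsilon/(8\kappa\tau)$ and each decay mass $\tau^{-2}$, and dividing the rest equally among the transports. All entries are positive when $\tau$ is large.

\subsection{The interaction and its Gibbs measures}

Let $N$ be the number of reactions, and identify the set of reactions with $\ZZ_N$ in any way. The alphabet is
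\[ \A=G\times(\ZZ_N\times G)^{S_0}. \]
Write $\mb{x}(v)=\big(u_v,(h_{v,s})_{s\in S_0}\big)$, and let $u_v^{\out}(\sigma)$, $u_v^{\inn}(\sigma)$ be the coefficients of $u_v$. A configuration determines the contents of the registers, and a \emph{control} $(g_v,n_v)\in\ZZ_N\times G$ located at each site, by
\begin{equation}\label{eq:derived}
\xi(v,\sigma)=u_v^{\out}(\sigma)+u^{\inn}_{t(\sigma)v}(\sigma),\qquad
(g_v,n_v)=\sum_{s\in S_0}h_{sv,s}-(0,u_v).
\end{equation}
Every choice of contents and controls comes from some configuration. Adding $z$ to $u_v$ applies $z$ at $v$ and subtracts $z$ from $n_v$.

We regard $g_v$ as a reaction, hence as a nonzero element of $G$, and call the control \emph{proper} if $n_v\in\{0,g_v\}$. Let $K=1+2\sum_\sigma E_\sigma(2)$. The registers which depend on $u_v$ always have total energy at most $K-1$. Our interaction is
\[ \varphi(\mb{x})=\beta\sum_\sigma E_\sigma\big(\xi(e,\sigma)\big)+\beta K\,\1_{n_e\notin\{0,g_e\}}-\log p(g_e). \]
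It depends only on $\ball{e}{1}$, and it is nearest-neighbor if $S_0=\{s_0\}$.

The equilibrium statements are collected in the next proposition, which is proved in Section \ref{sec:static}.

\begin{prop}\label{prop:static}
For all values of the parameters, $\varphi$ satisfies (i), and every interaction sufficiently close to $\varphi$ has a unique Gibbs measure. If $S_0=S$, then $\varphi$ also satisfies (iii) and (iv).
\end{prop}

\subsection{Glauber dynamics}

The entry $h_{v,s}$ occurs only in the control of $s^{-1}v$. The entry $u_v$ occurs only in registers and in the control of $v$. So these entries are independent under $c_v$. As $\beta\to\infty$, the kernel $c_v$ converges to the following \emph{ideal rule} $c_v^\infty$.
\begin{itemize}
\item For each $s\in S_0$, the control of $s^{-1}v$ is replaced by an independent pair $(g,n)$, where $g$ has law $p$ and $n$ is uniform on $\{0,g\}$.
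\item The entry $u_v$ is chosen uniformly among the values which minimize the energy of the registers depending on it, subject to the control of $v$ being proper.
\end{itemize}
The constraint in the second step comes from the choice of $K$. If $n_v=g_v$, the step either applies $g_v$ or does nothing. If $n_v=0$, it either applies $-g_v$ or does nothing.

Given $\delta>0$, for all large $\beta$ we have
\begin{equation}\label{eq:minor}
c_v(\mb{x},\ta)\ge(1-\delta)\,c_v^\infty(\mb{x},\ta)\qquad\text{for all }v,\mb{x},\ta.
\end{equation}
This is the only property of the rates, besides finite range, that we use.

We construct the process from independent rate-$1$ Poisson processes of \emph{rings} at the sites. It is convenient to define them on all of $\RR$; rings at negative times have no effect. Each ring is independently a \emph{fault} with probability $\delta$. A ring at $v$ also carries an independent mark $(g,n)$ for each of the sites $s^{-1}v$, $s\in S_0$, with the law above, and a uniform variable for any other choices. At a ring which is not a fault we follow the ideal rule, using the marks. At a fault we use the kernel $(c_v-(1-\delta)c_v^\infty)/\delta$. As usual, almost surely the trajectory in a bounded region of space-time is determined by finitely many rings.

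A \emph{draw} of $g$ for $v$ is a ring in $S_0v$ whose mark for $v$ has first entry $g$. An \emph{offer} of $g$ at $v$ consists of two consecutive rings in $\{v\}\cup S_0v$, of which the first is a draw with mark $(g,g)$ and the second is at $v$. If neither is a fault, then $g$ is applied at the second ring whenever this lowers the energy. Draws and offers are defined without reference to the configuration or the faults.

\subsection{Debris}

Fix a message. The \emph{origin} of a register $(v,(\lambda,k))$ is the site $(t_{k-1}\cdots t_1)^{-1}v$, where $t_1,t_2,\dots$ is the route of $\lambda$. For $y\in T$, the \emph{wire} of $y$ consists of the registers with origin $y$ and label $\lambda_y$, ordered by $k$. It runs along the route of $y$, and different wires have no register in common.

Start the dynamics from a configuration in which the first register of each wire holds a packet, all other registers have content $0$, and each control is $(g,0)$ for a transport $g$.

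The following objects are called \emph{debris}: registers with content $2$, registers with content $1$ which belong to no wire, and improper controls. The \emph{weight} of a piece of debris is its energy if it is a register and $K$ if it is a control. Initially there is no debris.

\begin{lemma}\label{lem:weight}
Suppose that a ring is not a fault, and that it changes an object which is debris just before or just after the ring. Then it lowers the total weight of debris by at least $1$.
\end{lemma}

\begin{proof}
Let the ring be at $v$. Replacing neighboring controls by proper ones can only remove debris, so we need only consider the change in $u_v$. If the control of $v$ was improper, it becomes proper. This removes weight $K$, while the registers gain at most $K-1$.

Otherwise, any change in $u_v$ applies $\pm g$ for a reaction $g$ and does not raise the energy. Suppose first that one of the changed registers has content $2$ before or after. The energy of the registers with content $2$ then changes by $9R$ times a nonempty signed sum of distinct powers of $2$. So this change is at least $9R$ in absolute value. The contribution of registers with content $1$ changes by less than $8R$, both in the energy and in the weight. Hence the first change is negative, and the weight drops by more than $R$.

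In the remaining case, all changed registers pass between $0$ and $1$. Then $-g$ would raise the energy, so the element applied is $g$. A decay removes a packet and creates nothing. A transport preserves origin and label, so it either moves a packet along a wire or lowers the weight of a piece of debris by $1$.

Finally let $g$ be a fusion with output label $\lambda$. An input which lies on a wire is terminal and has nonzero index, so it belongs to a child of $v$. If two inputs lie on wires, then $v\in T$, and by \eqref{eq:share} the functions $L_\lambda$ and $L_{\lambda_v}$ agree at two points. Then $\lambda=\lambda_v$, the output lies on the wire of $v$, and debris can only be removed. If at most one input lies on a wire, then debris of weight at least $2R$ is removed and debris of weight at most $2R-1$ is created.
\end{proof}

Thus debris cannot grow by feeding on the packets in the wires. This lets us show that it stays sparse forever. Given $\tau'>0$, a \emph{cell} is a set $\{v\}\times[n\tau',(n+1)\tau']$ with $n\ge0$ an integer. It is \emph{dirty} if there is debris located at $v$ at some time in its interval. The following is proved in Section \ref{sec:sparse}.

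\begin{prop}\label{prop:sparse}
Fix $m$, $\tau$ and $0<\eta<1$. There are $\tau'\ge3\tau$ and $\delta_0>0$ such that, for every $\delta\le\delta_0$, every message and every finite set $F$ of cells,
\[ \PP(\text{all cells in $F$ are dirty})\le\eta^{\abs{F}}. \]
\end{prop}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

It remains to show that the wires rarely run out of packets. Let $I_n=[n\tau,(n+1)\tau]$, and write $I_{n,n'}=I_n\cup\dots\cup I_{n'}$. Throughout this section $n\ge0$ is even. Say that $v\in T$ \emph{starves at $n$} if its wire holds no packet at any time in $I_n$. No site starves at $0$.

For $v\in T$ and $1\le a\le m$, let $g_{v,a}$ be the fusion whose output label is $\lambda_v$ and whose input labels are those of team $a$. It is a reaction by \eqref{eq:share}. Call team $a$ \emph{ready} at $(v,n)$ if $g_{v,a}$ is not drawn for $v$ during $I_{n-1,n+1}$, but is offered at $v$ during $I_{n+2}$.

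Call $(v,n)$ \emph{quiet} if the following hold.
\begin{enumerate}
\item[(Q1)] There is no fault in $\ball{v}{R+1}$ during $I_{n-1,n+2}$.
\item[(Q2)] Each site of $\ball{v}{R}$ has a draw during $I_{n-1}$, and has no draw of a decay during $I_{n-1,n+2}$.
\item[(Q3)] If $I_{n+1}$ is divided into $R$ equal parts, then during each part every transport is offered at every site of $\ball{v}{R}$.
\item[(Q4)] There is no debris located in $\ball{v}{R+1}$ during $I_{n,n+2}$.
\end{enumerate}

\begin{lemma}\label{lem:keep}
Suppose $(v,n)$ is quiet, and let $y$ be $v$ or a child of $v$. During $I_{n,n+2}$, packets on the wire of $y$ move only forward. A packet can leave this wire at a time $t\in I_{n,n+2}$ only if $y$ belongs to a team $a$ of some site $v'$, and only through the fusion $g_{v',a}$ at $v'$. In that case $g_{v',a}$ was drawn for $v'$ during $[(n-1)\tau,t]$.
\end{lemma}

\begin{proof}
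The wire can be changed only by rings along its route, which lies in $\ball{v}{R}$. By (Q1) and (Q2), the reaction in the control of such a site at time $t$ was drawn during $[(n-1)\tau,t]$, or else $n=0$ and it is the initial transport. In particular it is not a decay. By (Q1), (Q4) and the proof of Lemma \ref{lem:weight}, every change is a transport along a wire or a fusion whose inputs all lie on wires. A fusion of this kind at a site $v'$ is one of the $g_{v',a}$.
\end{proof}

Call $(v,n)$ \emph{good} if it is quiet and at least two teams are ready, and \emph{bad} otherwise.

\begin{lemma}\label{lem:branch}
If $(v,n)$ is good and $v$ starves at $n+2$, then at least two children of $v$ starve at $n$.
\end{lemma}

\begin{proof}
We show that each ready team $a$ has a member which starves at $n$. Suppose not, so that each of its three wires holds a packet at some time in $I_n$. By readiness and Lemma \ref{lem:keep}, no packet leaves these wires during $I_{n,n+1}$. By (Q3), the leading packet on each wire advances during each part of $I_{n+1}$ until it is terminal. So all three terminal registers hold packets at the beginning of $I_{n+2}$, and they keep them until $g_{v,a}$ is applied.

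Consider an offer of $g_{v,a}$ during $I_{n+2}$. If $g_{v,a}$ has not been applied earlier in $I_{n+2}$, then it is applied now, unless the first register of the wire of $v$ already holds a packet. In every case that wire holds a packet at some time in $I_{n+2}$, a contradiction.
\end{proof}

We now choose the parameters. The rings in $S_0v$ have rate $\kappa$, and asymptotically a fraction $1/(\kappa+1)$ of them are followed directly by a ring at $v$. The marks are independent of the ring times and of each other. So for fixed $m$, as $\tau\to\infty$, the $2m$ counts of draws and offers in the definition of readiness converge jointly to independent Poisson variables, with means $3\varepsilon/8$ and $\varepsilon/(16(\kappa+1))$ respectively. Hence the number of ready teams converges in law to $\Bin(m,\pi)$, where
\[ \pi=e^{-3\varepsilon/8}\big(1-e^{-\varepsilon/(16(\kappa+1))}\big)>0 \]
does not depend on $m$. Its law is the same for all $v$, $n$ and messages.

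Put $\zeta=\varepsilon/(144m^2)$. Since $\PP(\Bin(m,\pi)\le1)$ decays exponentially in $m$, we can fix $m$ so that
\[ \PP\big(\Bin(m,\pi)\le1\big)<\zeta^{3b_2}. \]
Now fix the forest, $R$ and the reactions, and put $\zeta_1=\zeta^{3b_{2R+2}}$.

As $\tau\to\infty$, the probability that (Q2) or (Q3) fails tends to $0$. Indeed, the expected number of draws of decays in (Q2) is $O(1/\tau)$, while the mass of each transport stays bounded below. Fix $\tau$ so that this probability is at most $\zeta_1/2$ and
\begin{equation}\label{eq:ready}
\PP\big(\text{fewer than two teams are ready at }(v,n)\big)\le\zeta^{3b_2}.
\end{equation}
Apply Proposition \ref{prop:sparse} with $\eta=\zeta_1/(2b_{R+1})$. Take $\delta\le\delta_0$ so small that (Q1) fails with probability at most $\zeta_1/2$. Finally, choose $\beta$ so that \eqref{eq:minor} holds with $\delta/2$ in place of $\delta$. Then \eqref{eq:minor} holds with $\delta$ for every interaction close enough to $\varphi$, and the rest of the argument applies to all of them.

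\begin{lemma}\label{lem:bad}
If $v_1,\dots,v_L\in T$ are distinct and $n_1,\dots,n_L\ge0$ are even, then
\[ \PP\big((v_i,n_i)\text{ is bad for every }i\big)\le3(2\zeta)^L. \]
\end{lemma}

\begin{proof}
A pair can be bad for three reasons: fewer than two teams are ready, one of (Q1)--(Q3) fails, or (Q4) fails. One reason must apply to at least $L/3$ of the pairs. There are at most $3\cdot2^L$ choices for the reason and the set of pairs, so it suffices to bound the probability of each choice by $\zeta^L$.

The first reason depends only on the rings in $\ball{v_i}{1}$. We can select at least $L/(3b_2)$ of the sites at mutual distance greater than $2$. Their events are independent, and \eqref{eq:ready} gives the bound.

For the other reasons, select $k\ge L/(3b_{2R+2})$ of the sites at mutual distance greater than $2R+2$, so that the balls $\ball{v_i}{R+1}$ are disjoint. Conditions (Q1)--(Q3) depend only on the rings in these balls. So the second reason has probability at most $\zeta_1^k\le\zeta^L$. Since $\tau'\ge3\tau$, the region in (Q4) is covered by $2b_{R+1}$ cells. By Proposition \ref{prop:sparse}, the third reason has probability at most $(2b_{R+1}\eta)^k=\zeta_1^k$.
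\end{proof}

\begin{prop}\label{prop:starve}
Each $v\in T$ starves at $n$ with probability at most $12\zeta$.
\end{prop}

\begin{proof}
Suppose that $v$ starves at $n$. We explain this recursively. Given a site $y$ which starves at $n'+2$, stop if $(y,n')$ is bad. Otherwise use Lemma \ref{lem:branch} to pass to two children which starve at $n'$. The recursion terminates, because no site starves at $0$.

It produces a finite binary subtree of the forest, rooted at $v$, such that $(y,n-2d-2)$ is bad for every leaf $y$ of depth $d$. The leaves are distinct sites. There are at most $4^{L-1}$ shapes of binary tree with $L$ leaves, and at most $(3m)^2$ choices of children at each of the $L-1$ internal vertices. By Lemma \ref{lem:bad}, the probability is at most
\[ \sum_{L\ge1}(36m^2)^{L-1}\cdot3(2\zeta)^L=6\zeta\sum_{L\ge1}(72m^2\zeta)^{L-1}\le12\zeta.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
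By Proposition \ref{prop:static}, only (ii) remains. Define $D(\mb{x})=w$ if some register with origin $e$ holds a packet and all such registers have symbol $w$. Otherwise let $D(\mb{x})=\varnothing$. This is a local function, and $D(v\mb{x})$ reads the registers of $\mb{x}$ with origin $v$.

Fix $v\in T$ and $t\ge0$. Take $n=0$ if $t\in I_0$, and otherwise choose an even $n$ with $t\in I_{n+1,n+2}$. Consider three conditions:
\begin{itemize}
\item $v$ does not starve at $n$;
\item $(v,n)$ is quiet;
\item if $v$ belongs to team $a$ of a parent $v'$, then $g_{v',a}$ is not drawn for $v'$ during $I_{n-1,n+2}$.
\end{itemize}
They fail with probability at most $12\zeta$, $2\zeta_1$ and $\varepsilon/2$ respectively, and the sum of these is less than $\varepsilon$.

If all three hold, then the wire of $v$ holds a packet at some time in $[n\tau,t]$. By Lemma \ref{lem:keep} it still holds one at time $t$. By (Q4), no register with origin $v$ outside this wire holds a packet. Hence $D(v\mb{X}_t)=\mb{w}(v)$.
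\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:many}]
For each message $\mb{w}$, let $\nu_{\mb{w}}$ be a weak limit point of the time averages of the laws of $\mb{X}_t$. It is stationary. Since $D$ is local, it gives mass at least $3/4$ to each event $\{D(v\mb{x})=\mb{w}(v)\}$. So these measures are at mutual total variation distance at least $1/2$. There are uncountably many of them, because a paradoxical set is infinite.

If there were only countably many extremal stationary measures, then by Choquet's theorem every stationary measure would be a countable mixture of them. The stationary measures would then be separable in total variation, a contradiction.
\end{proof}

\section{Connection to amenability and growth}

We first prove two known facts in the form we need. The first is Holley's argument \cite{holley}; see \cite{mop} for its extension to amenable groups.

\begin{lemma}\label{lem:holley}
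If $\Gamma$ is amenable, then for any interaction every shift-invariant stationary measure $\nu$ is Gibbs.
\end{lemma}

\begin{proof}
Let $\Lambda$ be finite. The marginal $\nu_\Lambda$ has full support, since the rates are bounded below. Put
\[ f(\mb{x})=\log\nu_\Lambda(\mb{x})+\sum_{\gamma\st\ball{\gamma}{1}\subseteq\Lambda}\varphi(\gamma\mb{x}). \]
Write $\nu c_v$ for the law obtained from $\nu$ by resampling $v$. Stationarity gives $\sum_{v\in\Lambda}(\nu c_v-\nu)f=0$. Every term is at most a constant $C$ independent of $\Lambda$, because $\varphi$ is bounded and $\log r\le r$ bounds the contribution of the logarithm by $\abs{\A}$.

Suppose $\ball{v}{2}\subseteq\Lambda$, and let $\rho$ be the conditional law at $v$ given the rest of $\Lambda$. As a function of the letter at $v$, $f$ equals $\log(\rho/c_v)$ plus a constant. Therefore
\[ (\nu c_v-\nu)f=-\EE_\nu\big[\KL(c_v\|\rho)+\KL(\rho\|c_v)\big]\le-\KL(\nu_\Lambda\|\nu_\Lambda c_v)\le0. \]
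For $k\ge2$, let $d_k=\KL(\nu_{\ball{e}{k}}\|\nu_{\ball{e}{k}}c_e)$. By shift-invariance and monotonicity of relative entropy,
\[ d_k\,\abs{\{v\st\ball{v}{k}\subseteq\Lambda\}}\le C\,\abs{\{v\in\Lambda\st\ball{v}{2}\not\subseteq\Lambda\}}. \]
Letting $\Lambda$ run through a F{\o}lner sequence gives $d_k=0$ for every $k$. So $\nu c_e=\nu$, and by shift-invariance $\nu$ is Gibbs.
\end{proof}

The second is the argument of Stroock and Zegarli\'nski \cite{sz}.

\begin{lemma}\label{lem:sz}
If $\Gamma$ has subexponential growth, then every interaction which satisfies (iii) and has a unique Gibbs measure $\mu$ has ergodic dynamics.
\end{lemma}

\begin{proof}
Fix a local function $f$ and an initial configuration $\mb{x}$. Let $\Lambda=\ball{e}{\lceil Mt\rceil}$, and compare the dynamics with the one which ignores all rings outside $\Lambda$. The two give the same value of $f$ at time $t$ unless some chain of $k=Mt/2-O(1)$ rings ends at a site on which $f$ depends. Here the rings of a chain occur at increasing times in $[0,t]$, each within distance $2$ of the previous one. The expected number of such chains is $O((b_2t)^k/k!)$, which tends to $0$ if $M$ is a large constant.

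A logarithmic Sobolev inequality implies exponential decay of relative entropy \cite{dsc}. So at time $t$ the second dynamics has relative entropy at most $Ce^{-ct}\abs{\Lambda}$ with respect to $\mu_\Lambda^{\mb{x}}$, for constants $C,c>0$. This tends to $0$ by subexponential growth. Pinsker's inequality now gives $\EE f(\mb{X}_t)-\mu_\Lambda^{\mb{x}}f\to0$. Every limit point of the measures $\mu_\Lambda^{\mb{x}}$ is Gibbs, so $\mu_\Lambda^{\mb{x}}f\to\mu f$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

(a) If $\Gamma$ is nonamenable, apply Theorem \ref{thm:A} with $T=\Gamma$. Conversely, suppose that $\Gamma$ is amenable and that some interaction stores $\{0,1\}$ on $\Gamma$ with error $1/4$. For $i\in\{0,1\}$, consider the stationary measures which give mass at least $3/4$ to $\{D(v\mb{x})=i\}$ for every $v$. They form a compact convex set which is preserved by the shift. It is nonempty, by time-averaging with the constant message $i$. By amenability it contains a shift-invariant measure, which is Gibbs by Lemma \ref{lem:holley}. The sets for $i=0$ and $i=1$ are disjoint, so there are at least two Gibbs measures.

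(b) The first two assertions are Lemma \ref{lem:sz} and Corollary \ref{cor:many}. A finitely generated linear or elementary amenable group is either virtually nilpotent or contains a free subsemigroup on two generators \cite{tits,rosenblatt,chou}. In the first case it has polynomial growth, and in the second it is not supramenable. \qed

\section{Proofs of statements involving Gibbs measures and debris}

\subsection{Product structure (Proof of Proposition \ref{prop:static})}\label{sec:static}

Define a new letter $(\Theta\mb{x})(v)$, consisting of
\begin{itemize}
\item the pair $\big(u_v^{\out}(\sigma),u^{\inn}_{t(\sigma)v}(\sigma)\big)$ for each species $\sigma$,
\item the control $(g_v,n_v)$, and
\item the entries $h_{v,s}$ for $s\in S_0\setminus\{s_0\}$.
\end{itemize}
The only entries omitted are the $h_{s_0v,s_0}$, and \eqref{eq:derived} can be solved uniquely for them. So $\Theta$ is a shift-equivariant homeomorphism onto a full shift. Changing the new letter at $v$ changes $\mb{x}$ only inside $\ball{v}{2}$. Moreover $\varphi(v\mb{x})=\psi\big((\Theta\mb{x})(v)\big)$ for a function $\psi$ of a single new letter.

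Gibbs measures exist by compactness. Let $\mu$ be one. The new letters away from $v$ determine $\mb{x}$ outside $\ball{v}{2}$. So by the Gibbs property in that ball, the new letter at $v$ has conditional law proportional to $e^{-\psi}$ given all the others. Therefore $\Theta_*\mu$ is the i.i.d.\ measure with this marginal, and $\mu$ is unique.

The same reasoning applies to any interaction $\varphi'$. It shows that $\Theta$ carries Gibbs measures for $\varphi'$ to Gibbs measures for the finite-range potential $\varphi'\circ\Theta^{-1}$. If $\varphi'$ is close to $\varphi$, this potential is a single-site term plus a small term of fixed range. It then has a unique Gibbs measure by Dobrushin's criterion \cite[Chapter 8]{georgii}.

Next we prove the logarithmic Sobolev inequality. By tensorization \cite{dsc}, $\Theta_*\mu$ satisfies one for changes of a single new letter. Each such change can be carried out by changing the letters of $\mb{x}$ in a ball of radius $2$ one at a time. By Cauchy--Schwarz, the squared increment of $f$ is at most $b_2$ times the sum of the squared increments along the way. Modifying a configuration inside such a ball changes its conditional probability by a bounded factor, and each site lies in $b_2$ balls. Integrating and summing gives the inequality for $\mu$. This proves (i).

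Now let $S_0=S$, and fix a finite $\Lambda$ and a boundary condition $\mb{y}$. Let $\Lambda_0$ be the set of sites of $\Lambda$ with no neighbor in $\Lambda$. For each $v\in\Gamma$ which has a neighbor in $\Lambda$, choose one such neighbor $sv$ and call the entry $h_{sv,s}$ \emph{eliminated}. We parametrize $\A^\Lambda$ by the following coordinates:
\begin{itemize}
\item the control of each site which has a neighbor in $\Lambda$;
\item each entry $h_{v,s}$, $v\in\Lambda$, which is not eliminated;
\item the vector $u_v$, for each $v\in\Lambda_0$;
\item for each register, those of its two summands in \eqref{eq:derived} which belong to sites of $\Lambda\setminus\Lambda_0$, taken together as one coordinate.
\end{itemize}
This is a bijection, since the eliminated entries are recovered from \eqref{eq:derived}.

Each register depends on at most one coordinate: if one end of its edge is in $\Lambda_0$, then the other is outside $\Lambda$. Each control is itself a coordinate, or is a function of $u_v$ for a single $v\in\Lambda_0$, or is fixed by $\mb{y}$. So the coordinates are independent under $\mu_\Lambda^{\mb{y}}$. Their laws have full support and come from a finite list which does not depend on $\Lambda$ or $\mb{y}$. Changing one coordinate changes only letters of $\Lambda$ inside a ball of radius $2$. Tensorization and the comparison above now prove (iii).

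Finally, the letter at $v\in\Lambda$ is a function of some coordinates and of the values of $\mb{y}$ in $\ball{v}{2}$. The coordinates involved are controls, entries $h$, and those containing parts of $u_v$ or of $u_{v'}$ for a neighbor $v'\in\Lambda$. Laws of the first two kinds do not depend on $\mb{y}$, and laws of the third kind depend only on $\mb{y}$ in $\ball{v}{2}$. Since the coordinates are independent, (iv) follows. \qed

\subsection{Sparseness of debris (Proof of Proposition \ref{prop:sparse})}\label{sec:sparse}

We may assume that $F$ is nonempty. Stop the process at a multiple of $\tau'$ beyond all cells of $F$, and consider only the cells up to that time. We may also treat the faults outside a large finite set of sites as ordinary rings. As that set increases to $\Gamma$, the trajectory near $F$ almost surely agrees eventually with the original one, so it suffices to prove the bound for the modified process. This process has finitely many faults. By Lemma \ref{lem:weight} it has finitely many dirty cells.

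Call two distinct cells \emph{adjacent} if their sites are within distance $2$ and their time intervals meet. Each cell is adjacent to at most $\Delta=3b_2$ others. Call a cell $Q=\{v\}\times I$ \emph{serviced} if every decay is offered at $v$ during $I$. Let $M(Q)$ be the number of faults in $\ball{v}{1}$ during $I$, counted before the modification above.

Let $\mathcal{C}$ be a connected component of the dirty cells. An \emph{event} of $\mathcal{C}$ is a ring which changes an object that, just before or just after the ring, is debris in a cell of $\mathcal{C}$. A ring at $v$ changes only objects located in $\ball{v}{1}$. So all the debris which it creates or changes belongs to a single component.

Follow the total weight of the debris in $\mathcal{C}$ through time. It starts at $0$ and is never negative. It does not change at multiples of $\tau'$, since debris present at such a time makes two adjacent cells dirty. An event which is a fault raises it by at most $K_1=(\kappa+2)K$. By Lemma \ref{lem:weight}, every other event lowers it by at least $1$. Hence
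\begin{equation}\label{eq:events}
\#\{\text{events of }\mathcal{C}\}\le(1+K_1)\sum_{Q\in\mathcal{C}}M(Q).
\end{equation}

Suppose that $Q=\{v\}\times I$ belongs to $\mathcal{C}$, is serviced, and has $M(Q)=0$. We claim that some event of $\mathcal{C}$ occurs in $\ball{v}{1}$ during $I$. If not, a piece of debris located at $v$ would stay unchanged throughout $I$. It cannot be the control, which is made proper by any draw. It cannot be a register $(v,\sigma)$ either. The decay $-\out(\sigma)$ lowers the energy of both nonzero contents, so it would be applied when it is offered. This proves the claim.

Almost surely each event accounts for at most $b_1$ cells in this way. Define
\[ Y(Q)=\1_{Q\text{ is not serviced}}+\big(1+b_1(1+K_1)\big)M(Q). \]
The claim and \eqref{eq:events} give
\begin{equation}\label{eq:density}
\sum_{Q\in\mathcal{C}}Y(Q)\ge\abs{\mathcal{C}}.
\end{equation}

The variables $Y(Q)$ are identically distributed, and $Y(\{v\}\times I)$ depends only on the rings in $\ball{v}{1}$ during $I$. So they are independent on any family of pairwise nonadjacent cells. Choose $\omega>0$ with $2^{\Delta+1}e^{-\omega}=\eta/2$. Every decay has positive mass under $p$, so the probability that a cell is serviced tends to $1$ as $\tau'\to\infty$. Also $M(Q)$ is Poisson with mean $\delta b_1\tau'$. We can therefore choose $\tau'\ge3\tau$, and then $\delta_0$, so that
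\[ \EE\,e^{\omega(\Delta+1)Y(Q)}\le2\qquad\text{for all }\delta\le\delta_0. \]
Any finite set $U$ of cells splits into $\Delta+1$ classes of pairwise nonadjacent cells. The inequalities of H\"older and Markov then give
\[ \PP\Big(\sum_{Q\in U}Y(Q)\ge\abs{U}\Big)\le(2e^{-\omega})^{\abs{U}}. \]

If all cells of $F$ are dirty, let $U$ be the union of their components. Then $U$ contains $F$, each component of $U$ meets $F$, and $\sum_{Q\in U}Y(Q)\ge\abs{U}$ by \eqref{eq:density}. At most $2^{\Delta k}$ sets of size $k$ have the first two properties. Indeed, such a set can be recovered by exploring outward from $F$ and recording, for each of its cells, which adjacent cells belong to it. Therefore
\[ \PP(\text{all cells in $F$ are dirty})\le\sum_{k\ge\abs{F}}2^{\Delta k}(2e^{-\omega})^k=\sum_{k\ge\abs{F}}(\eta/2)^k\le\eta^{\abs{F}}. \]
This completes the proof. \qed

\end{document}
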